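\documentclass[reqno, 12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\newterm}{\textsf}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\HH}{\operatorname{H}}
\numberwithin{equation}{section}

\title[Ranks of Cohen--Macaulay Modules over Hypersurfaces]{On the Ranks of Cohen--Macaulay Modules over Hypersurfaces of Arbitrary Degree}
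\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-free maximal Cohen--Macaulay module over an isolated hypersurface singularity in $n$ variables has rank at least $\exp(\sqrt n)/(14n^3)$. This holds over any field and is independent of the degree of the hypersurface. Buchweitz, Greuel and Schreyer conjectured an exponential bound, modeled on spinors, while the general bound due to Bruns is linear. We deduce that arithmetically Cohen--Macaulay bundles on hypersurfaces split in a superpolynomial range of ranks, and we give a relative version for degree $d$ hypersurface fibrations.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about how small an object in the matrix factorization category of a hypersurface can be. By Orlov's theorem \cite{Orl09}, graded matrix factorizations make up the nontrivial part of the derived category of a Fano hypersurface. For quadric fibrations, Kuznetsov \cite{Kuz08} describes this part by a sheaf of Clifford algebras. Ballard, Deliu, Favero, Isik and Katzarkov \cite{BDFIK} treat fibrations of any degree $d$, where an $A_\infty$-deformation of an exterior algebra takes the place of the Clifford algebra.

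A basic feature of Clifford algebras is that their representations are large: a spinor bundle on a smooth quadric in $\PP^{n-1}$ has rank $2^{\lfloor (n-3)/2\rfloor}$. Buchweitz, Greuel and Schreyer \cite{BGS} conjectured that this persists in every degree. Namely, a non-free maximal Cohen--Macaulay module over an isolated hypersurface singularity in $n$ variables should have rank
\begin{equation}\label{eq: BGS}
 \rho\geq 2^{\lfloor (n-3)/2\rfloor}.
\end{equation}

The best general bound that we know of in the literature is that of Bruns \cite{Bru81}, which gives $\rho\geq (n-2)/2$. More is known for bundles of rank two and three \cite{Kle78,MRR07,Tri17} and for generic polynomials \cite{Erm21}; the case of Ulrich modules is studied in \cite{BES17}. The analogous bound for total Betti numbers was proved by Walker \cite{Wal17} for modules in characteristic different from $2$, and by VandeBogert \cite{Van26} for finite complexes over regular rings of characteristic $2$. Both arguments filter a complex by its terms, which cannot be done for a matrix factorization.

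Our main result is a superpolynomial bound that holds for all hypersurfaces. Set
\[
 \beta(n):=\frac{\exp(\sqrt n)}{14\,n^3}.
\]

\begin{theorem}\label{thm: main}
Let $S$ be a regular local ring containing a field, let $w\in S$ be a non-zero non-unit, and let $M$ be a maximal Cohen--Macaulay module of rank $\rho$ over $S/(w)$. Let $\fp\subset S$ be minimal among the primes at which $M$ is not free, and let $n$ be its height. Then
\[
 \rho\geq\beta(n).
\]
In particular, if $M$ is not free and the singular locus of $S/(w)$ has codimension $c$ in $\op{Spec}S$, then $\rho\geq\beta(c)$.
\end{theorem}

Here ``rank $\rho$'' means that $M$ is free of rank $\rho$ at each minimal prime of $S/(w)$. The theorem says that the non-free locus has codimension at most $(1+o(1))(\log\rho)^2$, where Bruns's bound gives $2\rho+2$. We do not prove the conjecture \eqref{eq: BGS} itself, which predicts $2\log_2\rho+O(1)$. We have also not optimized the polynomial factor, so $\beta(n)$ overtakes the linear bound only when $n$ is about $900$.

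It is important that the theorem bounds the rank of $M$ and not only the size $r$ of its matrix factorization. If $w$ has multiplicity $d$, then $r\leq d\rho$, with equality for Ulrich modules. A lower bound on $r$ therefore says nothing about $\rho$ once $d$ is large.

The proof studies the identity element in the endomorphism complex of a factorization. It has three steps. In Section \ref{sec: annihilator}, working in positive characteristic, we find an ideal $J$ such that the identity is killed by $J^n$ in the derived category, but is not killed by any smaller fractional power than $J^1$ on a generic curve. The first property is a form of the Brian\c{c}on--Skoda theorem. The second is a local form of the orthogonality estimate of \cite{BDPP,BdFF}. In Section \ref{sec: surfaces}, we deform the potential to show that, on a surface, the homology of the endomorphism complex is bounded in terms of $\rho$, with no reference to $r$ or $d$. In Section \ref{sec: test}, we tensor with the cohomology of a supernatural bundle of Eisenbud and Schreyer \cite{ES09}, in the manner of \cite{EE17}. We place the roots of the bundle at the zeros of a Chebyshev polynomial, whose growth outside its interval of oscillation produces $\exp(\sqrt n)$. Frobenius is combined with such bundles in a related way in \cite{IMW23}.

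Our main application, in Section \ref{sec: applications}, is a Horrocks-type theorem. On any hypersurface in $\PP^{n-1}$, a vector bundle of rank less than $\beta(n)$ with no intermediate cohomology is a sum of line bundles. We also give a version for hypersurface fibrations, and an extension theorem for subschemes of codimension two.

\section{Background}\label{sec: background}

We first fix notation for matrix factorizations, following \cite{Eis80}, and then collect the results that we will quote. Length is denoted by $\ell$.

\begin{definition}
Let $(\Sigma,\fm)$ be a Noetherian local ring and $w\in\fm$ a non-zero-divisor. A \newterm{factorization} of $w$ is a finite free $\Z/2$-graded module $E=E^0\oplus E^1$ with an odd endomorphism $D$ such that $D^2=w$. We write $A:E^1\to E^0$ and $B:E^0\to E^1$ for the components of $D$. The factorization is \newterm{reduced} if the entries of $D$ lie in $\fm$.
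\end{definition}

The algebra $\op{End}(E)$ is a $\Z/2$-graded dg-algebra with differential $\delta=[D,-]$. We also regard it as a $2$-periodic complex, and we write $\HH=\HH^0\oplus\HH^1$. An element $g\in\Sigma$ \newterm{kills} $E$ if $g\cdot1$ is a boundary in $\op{End}(E)$. In that case, multiplication by $g$ is null-homotopic on $\op{End}(E)$.

Let $R=\Sigma/(w)$ and $M=\op{coker}A$. We use the following standard facts.
\begin{itemize}
\item Every factorization is a sum of a reduced one and copies of $(1,w)$ and $(w,1)$. It is killed by $1$ exactly when the reduced summand is zero.
\item The complex $\op{Hom}(E,R)$ is exact, and $\op{End}(E)\to\op{Hom}(E,M)$ is a quasi-isomorphism. In particular, $\HH^0(\op{End}E)$ is a quotient of $\op{End}_R(M)$.
\item If $\Sigma$ is regular, every maximal Cohen--Macaulay $R$-module is the sum of a free module and the cokernel of a reduced factorization.
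\end{itemize}

\begin{definition}
A factorization is \newterm{isolated of rank $\rho$} if it is killed by a power of $\fm$ and $\det A$ is a unit multiple of $w^\rho$.
\end{definition}

For such a factorization, $M$ is free of rank $\rho$ at every non-maximal prime of $R$.

\begin{lemma}\label{lem: reduction}
Suppose that a non-zero element of $k[[z_1,\dots,z_n]]$ has a non-zero reduced factorization which is isolated of rank $\rho$. Then the same is true for some algebraically closed field $k$ of positive characteristic, with the same $n$ and $\rho$.
\end{lemma}

\begin{proof}
The hypothesis provides a power series solution of the equations
\[
 D^2=w,\qquad [D,h_i]=z_i^N\quad(1\leq i\leq n),\qquad \det A=uw^\rho
\]
with $D(0)=0$, $u(0)\neq0$ and $w\neq0$. This is preserved by field extension, so we may assume that $k$ has characteristic zero. By Artin approximation \cite[Theorem 1.10]{Art69}, there is such a solution on an \'etale neighborhood of the origin in $\mathbb A^n_k$. Spread out the neighborhood over a finitely generated subring $k_0\subset k$ and complete along the origin. This gives a solution in $k_0[[z_1,\dots,z_n]]$. Now invert $u(0)$ and one non-zero coefficient of $w$, reduce modulo a maximal ideal, and pass to the algebraic closure.
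\end{proof}

For $\fm$-primary ideals in a local ring $S$ of dimension $n$, the mixed multiplicities are defined by
\[
 e(\fa^\alpha\fb^\gamma)=\sum_{i=0}^n\binom ni\,e(\fa^{[n-i]},\fb^{[i]})\,\alpha^{n-i}\gamma^i.
\]
They can only increase when the ideals are made smaller. A bar denotes integral closure.

\begin{theorem}\label{thm: multiplicities}
Let $S=k[[z_1,\dots,z_n]]$, with $k$ infinite and $n\geq2$.
\begin{enumerate}
\item If $\fa_j$, $j\geq1$, are $\fm$-primary ideals with $\fa_i\fa_j\subseteq\fa_{i+j}$, then the limits of $n!\,\ell(S/\fa_j)/j^n$ and of $e(\fa_j)/j^n$ exist and are equal.
\item If $\fa$ and $\fb$ are $\fm$-primary and $g\in\fb$ is general, then $e(\fa^{[n-1]},\fb^{[1]})=e(\fa;S/(g))$.
\item For every ideal $\fa$ there is a constant $c$ with $\overline{\fa^{\alpha}}\subseteq\fa^{\alpha-c}$ for all $\alpha\geq c$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first part is the volume-multiplicity formula \cite{Cut14}. The second is due to Risler and Teissier and the third to Rees; see \cite[Chapters 17 and 9]{HS06}.
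\end{proof}

\begin{theorem}\label{thm: splinter}
Let $S$ be a regular ring of characteristic $p>0$ and $Y\to\op{Spec}S$ a proper surjection. Then $S\to\RG(Y,\cO_Y)$ has a left inverse in $\op{D}(S)$.
\end{theorem}

\begin{proof}
For finite surjections this is due to Hochster \cite{Hoc73}. The proper case follows by \cite[Theorem 1.4]{Bha12}.
\end{proof}

We also need A.~Markov's inequality \cite{Riv90}: if $\chi$ is a real polynomial of degree $m$ and $\|\cdot\|$ is the supremum norm on an interval of length $L$, then
\begin{equation}\label{eq: Markov}
 \|\chi'\|\leq\frac{2m^2}{L}\|\chi\|.
\end{equation}
Finally, over a regular local ring every complex of flat modules is K-flat. So the periodic complexes below compute derived tensor products.

\section{The annihilator of the identity}\label{sec: annihilator}

In this section, $k$ is algebraically closed of characteristic $p>0$ and $S=k[[z_1,\dots,z_n]]$ with $n\geq3$. We fix a non-zero reduced factorization $E$ of $w\neq0$, isolated of rank $\rho$. For a power $q$ of $p$, let $E_q$ be obtained by raising the entries of $D$ to the $q$-th power. It is a factorization of $w^q$, again isolated of rank $\rho$. Set $C=\op{End}(E)$ and $C_q=\op{End}(E_q)$.

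Let $s$ be the rank of the matrix $\delta:C^1\to C^0$. On the punctured spectrum, $C$ is locally split exact, so $1\in C^0$ is locally in the image of $\delta$. Hence $s\geq1$, and the augmented matrix $(\delta\,|\,1)$ also has rank $s$. Let
\[
 \fb=I_s(\delta)\ \subseteq\ \fd=I_s(\delta\,|\,1)
\]
be the ideals of $s\times s$ minors. The ideal $\fb$ is $\fm$-primary. For a discrete valuation $v$ of $\op{Frac}S$ centered at $\fm$, set
\[
 a(v):=v(\fb)-v(\fd).
\]
Let $Y$ be the normalized blow-up of $\fb\fd$. Define an effective Cartier divisor $Z$ on $Y$ by $\fb\cO_Y=\fd\cO_Y(-Z)$.

\begin{lemma}\label{lem: local}
\begin{enumerate}
\item An element $g$ of the valuation ring $\cO_v$ kills $E_q\otimes\cO_v$ if and only if $v(g)\geq q\,a(v)$.
\item The natural map $C_q\otimes\cO_Y(-qZ)\to C_q\otimes\cO_Y$ is null-homotopic on every affine open subset of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
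Over $\cO_v$, the torsion submodules of $\op{coker}\delta$ and $\op{coker}(\delta\,|\,1)$ have lengths $v(\fb)$ and $v(\fd)$. The second is the quotient of the first by the submodule generated by $1$, so this submodule has length $a(v)$. Replacing $E$ by $E_q$ raises all minors to the $q$-th power. This proves (1).

Near a point of $Y$, the ideal $\fb\cO_Y$ is generated by one minor $\Delta$. By Cramer's rule, $1$ is a combination of the corresponding columns of $\delta$ with coefficients in $\Delta^{-1}\fd$. So, for a local equation $\sigma$ of $Z$, the element $\sigma\cdot1$ is a boundary in $C\otimes\cO_Y$. Applying Frobenius, $\sigma^q\cdot1$ is a boundary in $C_q\otimes\cO_Y$. Thus the section $1$ of $C_q\otimes\cO_Y(qZ)$ is locally a boundary, and hence a boundary on every affine open subset. Left multiplication by a primitive is the homotopy required in (2).
\end{proof}

Define ideals of $S$ by
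\[
 \fa_j:=\Gamma(Y,\cO_Y(-jZ)).
\]
An element $g\in S$ lies in $\fa_j$ if and only if $v(g)\geq j\,a(v)$ for the valuations $v$ given by the components of $Z$. The inequality then holds for every $v$, since $v$ has a center on $Y$. As $E$ is reduced, Lemma \ref{lem: local} gives $a(v)\geq1$ for the $\fm$-adic valuation. Therefore
\[
 \fb^j\subseteq\fa_j\subseteq\fm^j,\qquad\fa_i\fa_j\subseteq\fa_{i+j}.
\]

The next statement is a variant of the Brian\c{c}on--Skoda theorem, and its proof is in the spirit of \cite{LT81,MMRS}.

\begin{proposition}\label{prop: Skoda}
The composition $\fa_{nq}\hookrightarrow S\xrightarrow{\,1\,}C_q$ is zero in $\op{D}(S)$.
\end{proposition}

\begin{proof}
Suppose that $f$ and $f'$ are composable morphisms in $\op{D}(Y)$ which vanish on open sets $U$ and $U'$ respectively. Then $f'f$ vanishes on $U\cup U'$. Indeed, on this union $f$ factors through a complex supported on the complement of $U$. That complement is contained in $U'$, so a morphism out of this complex is determined by its restriction to $U'$.

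The scheme $Y$ is projective over $S$, and its closed fiber has dimension at most $n-1$. So some $n$ sections of an ample line bundle have no common zero, and $Y$ is covered by $n$ affine open sets. By Lemma \ref{lem: local} and the previous paragraph, the composition of the $n$ maps
\[
 C_q\otimes\cO_Y(-nqZ)\to\dots\to C_q\otimes\cO_Y(-qZ)\to C_q\otimes\cO_Y
\]
is zero in $\op{D}(Y)$. Hence so is $\cO_Y(-nqZ)\to C_q\otimes\cO_Y$. Applying $\RG$ and the projection formula, we see that
\[
 \fa_{nq}\to C_q\to C_q\otimes_S\RG(Y,\cO_Y)
\]
is zero. The second arrow has a left inverse by Theorem \ref{thm: splinter}.
\end{proof}

We next show that, for large $j$, the inequality $v(\fa_j)\geq j\,a(v)$ is nearly an equality on average over the Rees valuations of $\fa_j$.

Let $J=(x_1,\dots,x_n)$ be a minimal reduction of $\fa_j$ and let $P=k[[x_1,\dots,x_n]]$. Then $S$ is a free $P$-module of rank $\mu=e(\fa_j)$. Let $V\supset P$ be the ring of the order valuation of $P$. It has uniformizer $x_1$ and residue field $\kappa=k(x_2/x_1,\dots,x_n/x_1)$.

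Let $\widetilde S_V$ be the normalization of the domain $S_V=S\otimes_PV$. It is finite over $V$, as $V$ is excellent. Denote its valuations by $v_i$ and their residue degrees over $\kappa$ by $f_i$. The normalized blow-up of $J$ is finite over the blow-up of the closed point of $P$, so the $v_i$ are the Rees valuations of $J$. For a non-zero ideal $\mathfrak c\subseteq S$, set
\[
 \deg_j\mathfrak c:=\sum_if_i\,v_i(\mathfrak c)=\ell_V(\widetilde S_V/\mathfrak c\widetilde S_V).
\]
For $0\neq g\in S$ we have
\begin{equation}\label{eq: degree}
 \deg_j(g)=e(J;S/(g)),
\end{equation}
because both sides equal the order of the determinant of $g$ acting on the free $P$-module $S$. By Theorem \ref{thm: multiplicities}(2), it follows that $\deg_j\fb=e(\fa_j^{[n-1]},\fb^{[1]})$.

\begin{proposition}\label{prop: orthogonality}
We have
\[
 \liminf_{j\to\infty}\ \frac{j\,(\deg_j\fb-\deg_j\fd)}{e(\fa_j)}\geq1.
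\]
\end{proposition}

\begin{proof}
We adapt the argument of \cite[Section 4]{BDPP}. Let $\op{vol}$ be the common limit in Theorem \ref{thm: multiplicities}(1). It is at least $1$, since $\fa_j\subseteq\fm^j$.

Fix $j$ and a rational number $0<t<1$. For $N$ sufficiently divisible, set
\[
 \alpha=(1-t)N/j,\qquad\gamma=tN,\qquad I=\fa_j^\alpha\fb^\gamma.
\]
Choose $g\in\fd$ with $v(g)=v(\fd)$ for all the $v_i$ and for all components of $Z$. If $v$ is one of these valuations, $0\leq h\leq\gamma$, and $y\in(I:g^h)$, then
\[
 v(y)\geq\alpha\,v(\fa_j)+\gamma\,a(v).
\]
Hence $(I:g^h)$ is contained in both $\fa_N$ and $\overline{J^\alpha}$. The exact sequences
\[
 0\to S/(I:g^{h+1})\xrightarrow{\,g\,}S/(I:g^h)\to S/\big((I:g^h)+(g)\big)\to0
\]
for $0\leq h<\gamma$ then give
\[
 \ell(S/I)\geq\ell(S/\fa_N)+\gamma\,\ell\big(S/(\overline{J^\alpha}+(g))\big).
\]

Multiply by $n!/N^n$ and let $N\to\infty$. Using Theorem \ref{thm: multiplicities}(3) and \eqref{eq: degree}, we obtain
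\[
 \sum_{i=0}^n\binom ni(1-t)^{n-i}t^i\,\frac{e(\fa_j^{[n-i]},\fb^{[i]})}{j^{n-i}}
 \ \geq\ \op{vol}+nt(1-t)^{n-1}\frac{\deg_j\fd}{j^{n-1}}.
\]
Since $\fb^j\subseteq\fa_j$, each fraction on the left is at most $e(\fb)$. We use this for $i\geq2$ and get
\[
 nt(1-t)^{n-1}\,\frac{\deg_j\fb-\deg_j\fd}{j^{n-1}}\ \geq\ \op{vol}-(1-t)^n\frac{e(\fa_j)}{j^n}-2^ne(\fb)\,t^2.
\]
Let $j\to\infty$, divide by $nt$, and then let $t\to0$. The result is
\[
 \liminf_{j\to\infty}\frac{\deg_j\fb-\deg_j\fd}{j^{n-1}}\geq\op{vol}=\lim_{j\to\infty}\frac{e(\fa_j)}{j^n}.\qedhere
\]
\end{proof}

The following corollary collects what we need from this section.

\begin{corollary}\label{cor: parameters}
Let $0<\epsilon<1$. There are an integer $j$, a parameter ideal $J=(x_1,\dots,x_n)$ of colength $\mu$, and a constant $c$ such that the following hold for all $q$, with $K=\lceil nq/j\rceil$.
\begin{enumerate}[(a)]
\item The map $J^K\to C_q$ is zero in $\op{D}(S)$. In particular, every element of $J^K$ kills $E_q$.
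\item The image $W$ of $S_V\to\HH^0(C_q\otimes_PV)$ satisfies $\ell_V(W)\geq(1-\epsilon)\mu q/j-c$.
\item The element $w$ is a non-zero-divisor on $S/(x_2,\dots,x_{n-1})$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $j$ so that the ratio in Proposition \ref{prop: orthogonality} is at least $1-\epsilon$, and take $J$ as above. A general choice of generators of $J$ satisfies (c). Since $J^K\subseteq\fa_{jK}\subseteq\fa_{nq}$, Proposition \ref{prop: Skoda} gives (a).

By Lemma \ref{lem: local}(1), the kernel of $S_V\to W$ is contained in the ideal
\[
 \{y\in\widetilde S_V : v_i(y)\geq q\,a(v_i)\text{ for all }i\}.
\]
This ideal has colength $q(\deg_j\fb-\deg_j\fd)$ over $V$. So (b) holds with $c=\ell_V(\widetilde S_V/S_V)$.
\end{proof}

\section{Factorizations on surfaces}\label{sec: surfaces}

On a surface, the cokernel $M$ of a factorization lives on a curve. If $g$ kills the factorization, the length of $\op{End}(M)/g\op{End}(M)$ gives an upper bound for $\HH^0$. That length is $\rho^2$ times the intersection number of $g$ with the potential, which can be arbitrarily large. In this section we remove the dependence on the potential. We deform it to one of small intersection number without changing the length of the homology.

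\begin{proposition}\label{prop: surface}
Let $(\Sigma,\fm,k)$ be a complete Cohen--Macaulay local ring of dimension two. Let $E$ be a factorization of a non-zero-divisor $\varphi\in\fm$ which is isolated of rank $\rho$. If a system of parameters $g,h$ kills $E$, then
\[
 \ell\,\HH(\op{End}E)\leq4\rho^2\,\ell\big(\Sigma/(g,h)\big).
\]
\end{proposition}

We first construct the deformation.

\begin{lemma}\label{lem: deformation}
Over $\Sigma[[t]]$ there is a factorization $E_t=(E[[t]],D_t)$ of $\varphi_t=\varphi+th^2$ which is killed by $g$ and $h$, and for which $D_t\equiv D$ modulo $th$.
\end{lemma}

\begin{proof}
Choose odd endomorphisms $\eta,\zeta$ with $\delta\eta=h$ and $\delta\zeta=g$. The equation
\[
 \Theta=\eta\,(t-\Theta^2)
\]
has a unique solution $\Theta\in t\op{End}(E)[[t]]$, and this solution is odd. Set $\xi=\delta\Theta-h(t-\Theta^2)$. Applying $\delta$ to the equation gives
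\[
 \xi=\eta\,\delta(\Theta^2)=\eta\,(\delta\Theta\cdot\Theta-\Theta\cdot\delta\Theta)=\eta\,(\xi\Theta-\Theta\xi).
\]
As $t$ divides $\Theta$, every power of $t$ divides $\xi$. So $\xi=0$, and $D_t=D+h\Theta$ satisfies
\[
 D_t^2=\varphi+h\,\delta\Theta+h^2\Theta^2=\varphi+th^2.
\]

Let $\delta_t=[D_t,-]$. Then $\delta_t\eta=hu$, where $u=1+[\Theta,\eta]$ is invertible. Since $hu$ is a cycle and $h$ is a non-zero-divisor, $u$ is a cycle. Thus $h=\delta_t(\eta u^{-1})$ kills $E_t$. Similarly, $\delta_t\zeta=g+h[\Theta,\zeta]$ shows that $[\Theta,\zeta]$ is a cycle. Hence $h[\Theta,\zeta]$ is a boundary, and so is $g$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: surface}]
Let $\Sigma'$ be the localization of $\Sigma[[t]]$ at $\fm\Sigma[[t]]$. It is flat over $\Sigma$, with maximal ideal $\fm\Sigma'$ and residue field $k((t))$. So it is Cohen--Macaulay of dimension two, and base change to it preserves lengths. Let $E'=E_t\otimes\Sigma'$, with cokernel $M'$ over $R'=\Sigma'/(\varphi_t)$.

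The regular sequence $g,h$ acts null-homotopically on $\op{End}(E)\otimes\Sigma'$ and on $\op{End}(E')$. Reducing modulo $(g,h)$ therefore multiplies the length of the homology of each by four. The two reductions are the same complex, so
\begin{equation}\label{eq: same length}
 \ell\,\HH(\op{End}E)=\ell\,\HH(\op{End}E').
\end{equation}

Consider the ideal $I=(\varphi,h^2)$ in the one-dimensional Cohen--Macaulay ring $\Sigma/(g)$. The $\op{Proj}$ of its fiber cone is a finite subscheme of $\PP^1_k$, and $t$ is transcendental over $k$. So $\varphi+th^2$ generates a reduction of the extension of $I$ to $\Sigma'/(g)$. It follows that $g$ is a parameter of $R'$, and that
\begin{equation}\label{eq: small potential}
 \ell(R'/gR')=e(I)\leq e(h^2)=2\,\ell\big(\Sigma/(g,h)\big).
\end{equation}

Next, we check that $M'$ has rank $\rho$. The cokernel of $E_t$ is locally free over $\Sigma[[t]]/(\varphi_t)$ outside the zero locus of $\fm$. Every irreducible component of $\{\varphi_t=0\}$ has dimension two, so it contains a non-closed point of $\{t=0\}$. Such a point is outside the zero locus of $\fm$, and the rank there is $\rho$ because $E_0=E$.

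Hence $\op{End}_{R'}(M')$ is a Cohen--Macaulay module of rank $\rho^2$. Its quotient $\HH^0(\op{End}E')$ is killed by $g$, so
\begin{equation}\label{eq: even part}
 \ell\,\HH^0(\op{End}E')\leq\rho^2\,\ell(R'/gR').
\end{equation}

It remains to see that $\HH^1(\op{End}E')$ has the same length. For a finitely generated $R'$-module $X$, the homology of $\op{Hom}(E',X)$ has finite length. Set
\[
 \theta(X)=\ell\,\HH^0\op{Hom}(E',X)-\ell\,\HH^1\op{Hom}(E',X).
\]
This function is additive on short exact sequences. It vanishes on $R'$ by exactness. It vanishes on modules of finite length because the two components of $E'$ have the same rank. Since $M'$ contains $(R')^\rho$ with a quotient of finite length, $\theta(M')=0$. The proposition now follows from \eqref{eq: same length}, \eqref{eq: small potential} and \eqref{eq: even part}.
\end{proof}

\section{Testing against a supernatural bundle}\label{sec: test}

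Let $T_m$ be the Chebyshev polynomial of degree $m$, so that $T_m(\cosh y)=\cosh(my)$. We will deduce Theorem \ref{thm: main} from the following inequality.

\begin{theorem}\label{thm: inequality}
Let $k$ be a field, $n\geq3$ and $m=n-2$. If a non-zero element of $k[[z_1,\dots,z_n]]$ has a non-zero reduced factorization which is isolated of rank $\rho$, then
\[
 \int_0^1(1-t)\,T_m\Big(1+\frac{2t}n\Big)\,dt\ \leq\ 4n^2(1+2m^3)\,\rho^2.
\]
\end{theorem}

By Lemma \ref{lem: reduction}, we may work in the setting of Section \ref{sec: annihilator}. Fix $\epsilon$ and $q$, and use the notation of Corollary \ref{cor: parameters}. We set the last parameter aside and let
\[
 P'=k[[x_1,\dots,x_{n-1}]]\subset P,
\]
with maximal ideal $\fn$. The ring $S$ is flat over $P'$.

Put $K'=K+m$ and choose integers $1\leq b_1,\dots,b_m\leq K'$. Let $(u_l:y_l)$ be the coordinates on the $l$-th factor of $(\PP^1)^m$. The identity
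\[
 \sum_{i=0}^m x_{i+1}\lambda^i=\prod_{l=1}^m(u_l+\lambda y_l)
\]
defines a finite flat map $\nu:(\PP^1)^m\to\PP^m=\op{Proj}k[x_1,\dots,x_{n-1}]$. As in \cite{ES09}, consider the vector bundle
\[
 \cF=\nu_*\cO(b_1-1,\dots,b_m-1).
\]
By the K\"unneth formula,
\[
 \sum_i\dim\HH^i(\cF(t))=|\chi(t)|,\qquad\text{where }\chi(t)=\prod_{l=1}^m(t+b_l),
\]
and for $t\geq0$ all of the cohomology is in degree zero.

Let $Y'$ be the blow-up of the closed point of $\op{Spec}P'$. Let $\Xi$ be its exceptional divisor and $\tau:Y'\to\PP^m$ the projection, so that $\tau^*\cO(1)=\cO(-\Xi)$. For $b\in\Z$, set $\cN_b=\RG(Y',\tau^*\cF(b))$. Its $i$-th cohomology is the completion of the graded module $\bigoplus_{t\geq b}\HH^i(\cF(t))$. In particular, $G:=\cN_0$ is a module. There is an exact triangle
\begin{equation}\label{eq: triangle}
 G\to\cN_{-K'}\to\mathcal Q\to G[1],\qquad\HH^i(\mathcal Q)=\bigoplus_{-K'\leq t<0}\HH^i(\cF(t)).
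\end{equation}

The identity of $E_q$ gives a map $S\otimes_{P'}G\to\HH^0(C_q\otimes_{P'}G)$. Let $U$ be its image. We will estimate $\dim_kU$ from above and from below.

\begin{lemma}\label{lem: dies}
The image of $U$ in $\HH^0(C_q\otimes_{P'}\cN_{-K'})$ is zero.
\end{lemma}

\begin{proof}
Let $\mathcal D=\RG(Y',\cO(K'\Xi))$. The relative dualizing sheaf of $Y'$ is $\cO(m\Xi)$, and $\RG(Y',\cO(-K\Xi))=\fn^K$. Grothendieck duality therefore gives
\[
 \mathcal D\cong\mathbf R\!\op{Hom}_{P'}(\fn^K,P').
\]
Since $\dim P'\geq2$, the zeroth cohomology of each side is free of rank one. On the left it is generated by the canonical section $1$, and on the right by the inclusion $\fn^K\subset P'$. These generators correspond up to a unit.

As $\fn^K$ is perfect, we get
\[
 \HH^0(C_q\otimes_{P'}\mathcal D)\cong\op{Hom}_{\op{D}(P')}(\fn^K,C_q).
\]
The class $1\otimes1$ corresponds, up to a unit, to the composition $\fn^K\to J^K\to C_q$. This is zero by Corollary \ref{cor: parameters}(a). Now each $g\in G=\Gamma(Y',\tau^*\cF)$ defines a map $\mathcal D\to\cN_{-K'}$ which sends $1$ to the image of $g$. So $1\otimes g$ vanishes in $\HH^0(C_q\otimes_{P'}\cN_{-K'})$. These classes generate $U$ over $S$.
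\end{proof}

\begin{lemma}\label{lem: upper}
Let $\|\chi\|$ be the maximum of $|\chi|$ on $[-K',0]$. Then
\[
 \dim_kU\leq4\rho^2\mu K^2\,(1+2m^3)\,\|\chi\|.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem: dies} and \eqref{eq: triangle}, it suffices to bound the length of $\HH^{-1}(C_q\otimes_{P'}\mathcal Q)$.

Call a $P'$-module of the form $P'/(x_1^\alpha,x_2,\dots,x_{n-1})$ a \emph{string}. Let $\Sigma=S/(x_2,\dots,x_{n-1})$. By Corollary \ref{cor: parameters}, Proposition \ref{prop: surface} applies to $E_q\otimes\Sigma$ with the parameters $x_1^K$ and $x_n^K$. It gives
\[
 \ell\,\HH(C_q\otimes_S\Sigma)\leq4\rho^2\mu K^2.
\]
The tensor product of $C_q$ with a string is the cone of $x_1^\alpha$ on $C_q\otimes_S\Sigma$. So each of its homology groups has length at most $4\rho^2\mu K^2$, whatever the value of $\alpha$. It is therefore enough to filter the cohomology modules of $\mathcal Q$ by at most $(1+2m^3)\|\chi\|$ strings in total.

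The total cohomology of $\cF(t)$ has a basis of Laurent monomials $\prod_lu_l^{\alpha_l}y_l^{\gamma_l}$. Here $\alpha_l+\gamma_l=t+b_l-1$, and for each $l$ the two exponents are both non-negative or both negative. A monomial acts by multiplication, the result being zero if it is not a basis element. Filter the cohomology of $\mathcal Q$ by $\sum_l\gamma_l$. The elements $x_2,\dots,x_{n-1}$ raise this degree, while $x_1=\prod_lu_l$ preserves it. So the associated graded module is a direct sum of strings, one for each basis monomial which is not a multiple of $x_1$.

Such a monomial has $t=-K'$, or has $\alpha_l=0$ for some $l$. There are at most $\|\chi\|$ of the first kind. For given $t$ and $l$, a monomial of the second kind exists only if $t+b_l\geq1$, and their number is then $|\chi(t)|/(t+b_l)$. Since $\chi(-b_l)=0$, the mean value theorem and \eqref{eq: Markov} give
\[
 \frac{|\chi(t)|}{t+b_l}\leq\|\chi'\|\leq\frac{2m^2}{K'}\|\chi\|.
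\]
Summing over the $K'$ values of $t$ and the $m$ values of $l$ completes the count.
\end{proof}

For real $\lambda$, set
\[
 \Phi(\lambda)=\sum_{t\in\Z,\ 0\leq t<\lambda}(\lambda-t)\,\chi(t).
\]
This function is convex and non-decreasing, because $\chi(t)>0$ for $t\geq0$.

\begin{lemma}\label{lem: lower}
We have $\dim_kU\geq\mu\,\Phi\big(\ell_V(W)/\mu\big)$.
\end{lemma}

\begin{proof}
The ring $V$ contains the function field $k(x_2/x_1,\dots,x_{n-1}/x_1)$ of $\PP^m$, and $\op{Spec}V$ maps to $Y'$. Let $F$ be the pullback of $\tau^*\cF$ to $V$. It is the free $V$-module obtained from the generic fiber of $\cF$ by extension of scalars. Restriction gives a $P'$-linear map $G\to F$, which sends $g\in\HH^0(\cF(t))$ to $x_1^t\cdot(g/x_1^t)$. We obtain a map
\[
 \HH^0(C_q\otimes_{P'}G)\to\HH^0(C_q\otimes_PV)\otimes_VF.
\]
It takes $U$ onto the image of $S\otimes_{P'}G$ in $W\otimes_VF$.

Since $W$ is a torsion quotient of $S_V\cong V^\mu$, we can write $W\cong\bigoplus_{i=1}^\mu V/(x_1^{\lambda_i})$. For $t\geq0$, the $\kappa$-vector space $x_1^tW/x_1^{t+1}W$ has dimension $\mu_t=\#\{i:\lambda_i>t\}$. Choose $\mu_t$ elements $\sigma$ of a $P$-basis of $S$ such that the classes of the $x_1^t\sigma$ form a basis of this space.

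Consider the elements $\sigma x_n^{t-t'}\otimes g$, where $0\leq t'\leq t$ and $g$ runs through a basis of $\HH^0(\cF(t'))$. Their images lie in $x_1^t(W\otimes_VF)$, with leading terms
\[
 x_1^t\sigma\otimes(x_n/x_1)^{t-t'}\,(g/x_1^{t'}).
\]
These leading terms are linearly independent over $k$, since $x_n/x_1\in\kappa$ is transcendental over the function field of $\PP^m$. Therefore
\[
 \dim_kU\geq\sum_{t\geq0}\mu_t\sum_{t'=0}^t\chi(t')=\sum_{i=1}^\mu\Phi(\lambda_i).
\]
The lemma follows by convexity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: inequality}]
Let $L=q/j$. Lemmas \ref{lem: upper} and \ref{lem: lower}, together with Corollary \ref{cor: parameters}(b), give
\begin{equation}\label{eq: finite q}
 \Phi\big((1-\epsilon)L-c/\mu\big)\leq4\rho^2K^2(1+2m^3)\,\|\chi\|.
\end{equation}
We let $q\to\infty$ with $j$, $\mu$ and $c$ fixed. Then $K/L$ and $K'/L$ tend to $n$.

The zeros of $T_m(1+2t/n)$ are $-c_1,\dots,-c_m$, with $0<c_l<n$. Take $b_l=\lceil Lc_l\rceil$. Then $L^{-m}\chi(Lt)$ converges uniformly on compact sets to
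\[
 \pi(t)=\prod_l(t+c_l)=\pi(0)\,T_m(1+2t/n).
\]
The maximum of $|\pi|$ on $[-n,0]$ is $\pi(0)$. Divide \eqref{eq: finite q} by $L^{m+2}\pi(0)$. The left side is then a Riemann sum, and in the limit we get
\[
 \int_0^{1-\epsilon}(1-\epsilon-t)\,T_m\Big(1+\frac{2t}n\Big)\,dt\leq4n^2(1+2m^3)\,\rho^2.
\]
Finally, let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The function $\beta$ is less than $1$ on $[1,36]$ and increasing on $[36,\infty)$. Since $\rho\geq1$, we may assume that $n\geq36$. The second assertion also follows from the first, as $n\geq c$.

Write $M_\fp$ as the sum of a free module and the cokernel of a reduced factorization over $S_\fp$. This factorization is non-zero, and its cokernel has some rank $\rho'\leq\rho$. By minimality of $\fp$, it is killed by a power of $\fp$. The element $\det A/w^{\rho'}$ is a unit at every prime of height one, hence a unit. The completion of $S_\fp$ is a power series ring in $n$ variables over a field, so Theorem \ref{thm: inequality} applies.

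It remains to estimate the integral. For $0\leq t\leq1$, put $y=\sqrt{t/n}$. Then
\[
 T_m(1+2y^2)=\cosh(2m\op{arcsinh}y).
\]
Using $\op{arcsinh}y\geq y-y^3/6$, we find
\[
 2m\op{arcsinh}y\geq2\sqrt{nt}-\frac4{\sqrt n}-\frac1{3\sqrt n}\geq2t\sqrt n-1.
\]
So the integral is at least
\[
 \frac12\int_0^1(1-t)\exp(2t\sqrt n-1)\,dt=\frac{\exp(2\sqrt n)-1-2\sqrt n}{8n\exp(1)}\geq\frac{\exp(2\sqrt n)}{24n}.
\]
Since $4n^2(1+2m^3)\leq8n^5$, we conclude that $\rho^2\geq\exp(2\sqrt n)/(192n^6)\geq\beta(n)^2$.
\end{proof}

\begin{remark}
Among polynomials of degree $m$ bounded by $1$ on $[-n,0]$, the polynomial $T_m(1+2t/n)$ is the largest at every $t>0$. So no other choice of the $b_l$ improves the limit of \eqref{eq: finite q}. The length $n$ of this interval comes from the exponent in Proposition \ref{prop: Skoda}, and it is the reason that the argument stops short of \eqref{eq: BGS}.
\end{remark}

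\section{Bundles on degree $d$ hypersurface fibrations}\label{sec: applications}

We now return to projective geometry. The results of this section hold over any field and in any degree. They are vacuous when $\beta(n)\leq1$, so we assume $n\geq5$ throughout. A vector bundle $\cF$ on a hypersurface $X\subset\PP^{n-1}$ is \newterm{arithmetically Cohen--Macaulay}, or \newterm{ACM}, if $\HH^i(X,\cF(t))=0$ for all $t$ and all $0<i<\dim X$.

\begin{corollary}\label{cor: splitting}
Let $X\subset\PP^{n-1}$ be a hypersurface. Every ACM vector bundle on $X$ of rank less than $\beta(n)$ is a direct sum of line bundles $\cO_X(i)$.
\end{corollary}

\begin{proof}
The module $\bigoplus_t\HH^0(X,\cF(t))$ is maximal Cohen--Macaulay over the homogeneous coordinate ring, and locally free away from the vertex. By Theorem \ref{thm: main} it is free at the vertex. Hence it is free as a graded module.
\end{proof}

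For a fibration, the sum becomes a filtration.

\begin{corollary}\label{cor: fibration}
Let $\mathcal E$ be a vector bundle of rank $n$ on a variety $Y$. Let $X\subset\PP(\mathcal E)$ be a flat degree $d$ hypersurface fibration, with structure map $f:X\to Y$. Let $\cF$ be a vector bundle on $X$ of rank less than $\beta(n)$ whose restriction to every fiber is ACM. Then $\cF$ has a filtration with quotients $f^*\mathcal V_i\otimes\cO_X(-i)$, where the $\mathcal V_i$ are vector bundles on $Y$.
\end{corollary}

\begin{proof}
Let $\mathcal R$ be the relative homogeneous coordinate ring of $X$, and consider the finitely generated graded module $\mathcal M=\bigoplus_tf_*\cF(t)$. Since $\HH^1$ vanishes on the fibers, each $f_*\cF(t)$ is locally free and commutes with base change. By Corollary \ref{cor: splitting}, the fibers of $\mathcal M$ are free. Lift a homogeneous basis of one fiber to a neighborhood. The resulting map from a graded free $\mathcal R$-module is surjective after shrinking the neighborhood, and it is injective by comparison of ranks in each degree. So $\mathcal M$ is locally graded free. The submodules generated in degrees at most $i$ give the required filtration.
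\end{proof}

Thus the graded module attached to $\cF$ is projective, and it defines the zero object of the relative matrix factorization category of \cite{BDFIK}. Any bundle that is to play the role of a spinor bundle in degree $d$ must have rank at least $\beta(n)$.

Our last application is an extension theorem of Noether--Lefschetz type. Recall that the type of an ACM subscheme is the minimal number of generators of the canonical module of its coordinate ring.

\begin{corollary}
Let $X\subset\PP^{n-1}$ be a smooth hypersurface. Let $Z\subset X$ be an ACM subscheme of codimension two in $X$, of type less than $\beta(n)-1$. Then $Z=X\cap Z'$ for an ACM subscheme $Z'\subset\PP^{n-1}$ of codimension two.
\end{corollary}

\begin{proof}
Let $R$ be the coordinate ring of $X$, let $I\subset R$ be the ideal of $Z$, and let $s$ be the type. Up to a twist, $\op{Ext}^1_R(I,R)$ is the canonical module of $R/I$, and the higher Ext modules vanish. Its generators define a graded extension
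\[
 0\to F\to M\to I\to0,
\]
with $F$ free of rank $s$ and $\op{Ext}^i_R(M,R)=0$ for $i>0$. So $M$ is maximal Cohen--Macaulay of rank $s+1$, and it is free by Theorem \ref{thm: main}. By the Hilbert--Burch theorem, $I$ is generated by the maximal minors of $F\to M$.

Lift this matrix to the polynomial ring, and let $Z'$ be defined by the maximal minors of the lift. Then $X\cap Z'=Z$, so $Z'$ has codimension at least two. It is therefore ACM of codimension two.
\end{proof}

\end{document}
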